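# Almost every gate set is efficiently universal

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a compact connected semisimple Lie group and let $k\ge2$. We prove that for almost every $k$-tuple in $G$, the words of length $O(\log(1/\varepsilon))$ are $\varepsilon$-dense, even without inverses. This is the optimal order in the Solovay–Kitaev theorem. We also prove that for almost every tuple in a connected real algebraic group defined over $\mathbb Q$, all but a negligible proportion of the words of length $n$ are $e^{-O(n\log n)}$-separated. Both results rest on a Remez-type inequality for large families of polynomials that is uniform in the degree.

## 1. Introduction

Let $G$ be a Lie group and $\mathbf g=(g_1,\dots,g_k)\in G^k$. Let $S_n(\mathbf g)$ be the set of products of at most $n$ of the $g_i$. Let $W_n(\mathbf g)$ be the corresponding set when inverses are allowed. Metric Diophantine approximation on $G$ asks two questions about a Haar-random $\mathbf g$. How well do words approximate arbitrary elements, and how far apart are distinct words?

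Aka, Breuillard, Rosenzweig and de Saxcé [ABRS] answered the second question for rational nilpotent groups. They note that it is open for $SO(3)$, for the affine group of the line and for the motion group of the plane. This paper treats both questions beyond the nilpotent case.

### Approximation by words

For compact $G$ with a bi-invariant Riemannian metric, let $L_{\mathbf g}(\varepsilon)$ be the least $n$ such that $S_n(\mathbf g)$ is $\varepsilon$-dense. Counting volume gives
$$L_{\mathbf g}(\varepsilon)\ge(\dim G-o(1))\,\frac{\log(1/\varepsilon)}{\log k}.$$
For semisimple $G$ and tuples generating a dense subgroup, the known upper bounds are as follows.

* The Solovay–Kitaev theorem [Ki] gives word length $O(\log^\alpha(1/\varepsilon))$. The best exponent is Kuperberg's [Ku], which is any $\alpha>1.44042\ldots$, with inverses allowed.
* Without inverses, Varjú's work [V1] gives $\alpha\le3$. Bouland, Shyaka and Zhang [BSZ] give an algorithm with $\alpha=2.988$ in $SU(2)$.
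* Harrow, Recht and Chuang [HRC] call a tuple *efficiently universal* if $\alpha=1$ is possible, and they show that a spectral gap implies this. They ask which tuples are efficiently universal, and whether inverses are needed.
* A spectral gap is known for tuples with algebraic entries [LPS, BG1, BG2, BS, HS]. For random tuples it is an open conjecture of Gamburd, Jakobson and Sarnak [GJS]; see [PS].

To my knowledge, efficient universality was not known on any set of positive measure.

**Theorem 1.** *Let $G$ be a compact connected semisimple Lie group. There is a constant $C_G$ such that for every $k\ge2$, almost every $\mathbf g\in G^k$ and all sufficiently small $\varepsilon$,*
$$L_{\mathbf g}(\varepsilon)\le C_G\,\frac{\log(1/\varepsilon)}{\log k}.$$

This is optimal in both $\varepsilon$ and $k$, up to the value of $C_G$.

### Separation of words

The Diophantine conjecture [GJS, ABRS] says that for almost every tuple in a semisimple group, $W_n(\mathbf g)$ is $e^{-Cn}$-separated. The best known bound is $e^{-Cn^2}$, due to Kaloshin and Rodnianski [KR]. Varjú [V2] proved the exponential bound in a one-parameter family in the complex affine group. We reach the conjectured exponent, up to a logarithm, for almost all words.

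**Theorem 2.** *Let $\mathbf G\le GL_m$ be a connected algebraic group defined over $\mathbb Q$, and let $G=\mathbf G(\mathbb R)$. Let $k\ge2$ and $A>0$. There is $C$ such that the following holds for almost every $\mathbf g\in G^k$ and all large $n$. After deleting a proportion at most $n^{-A}$ of $W_n(\mathbf g)$, any two distinct remaining elements satisfy*
$$\|\gamma-\gamma'\|\ge e^{-Cn\log n}.$$

This covers $SU(d)$, $SL_d(\mathbb R)$, all connected adjoint semisimple groups, the affine group and $SO(2)\ltimes\mathbb R^2$.

We do not prove the Diophantine conjecture itself or the spectral gap conjecture. Theorem 1 is an existence statement and gives no efficient algorithm.

### The main tool

Take $N$ polynomials of degree $n$ that are $1$-separated in the supremum norm. Remez's inequality and a union bound show that their values at a typical point are $N^{-O(n)}$-separated. This is the source of the bound $e^{-Cn^2}$. We show that the exponent of $N$ becomes an absolute constant once a few polynomials are discarded.

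**Theorem 3.** *There is an absolute constant $C$ with the following property. Let $\mathcal F$ be a set of $N$ complex polynomials of degree at most $n$, where $n\ge1$. Assume that $\max_{[0,1]}|f-g|\ge1$ for distinct $f,g\in\mathcal F$. Let $q\ge\max(2,n,\log N)$.*

*Then for every $x\in[0,1]$ outside a set of measure at most $1/q$, there is $\mathcal G\subset\mathcal F$ with $|\mathcal G|\ge(1-1/q)N$ and*
$$|f(x)-g(x)|\ge(Nq^n)^{-C}\qquad\text{for all distinct }f,g\in\mathcal G.$$

The proof uses an auxiliary polynomial that vanishes on the jets of members of $\mathcal F$. Over finite fields this idea is due to Kalev and Ta-Shma [KT], following [GUV]. For exact tangencies of curves see Ellenberg, Solymosi and Zahl [ESZ]. Discretized real results for a fixed order of tangency or a fixed degree are due to Zahl [Za] and to Gan, Guo and Wang [GGW]. We need approximate tangencies of every order up to $n$, with $n$ comparable to $\log N$. Lemma 5 below provides this.

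Theorem 3 is proved in §2 and Theorem 2 in §3. In §4 we remove the logarithm for an exponentially large set of words. In §5 we deduce Theorem 1 using the product theorem of He and de Saxcé.

## 2. Proof of Theorem 3

We may replace $q$ by the ceiling of a bounded power of $q$. So we assume that $q$ is an integer, that it exceeds a large absolute constant, and that $q\ge100n$. We use this freely to absorb constants.

### 2.1. Profiles and stability

For a polynomial $h$ put
$$\|h\|_{x,r}=\max_{l\ge0}r^l|h^{(l)}(x)|.$$
Taylor's formula gives, for $x,z\in\mathbb C$,
$$\|h\|_{z,r}\le e^{|z-x|/r}\|h\|_{x,r}.\tag{1}$$
The *profile* at $x$ of a nonzero polynomial $h$ of degree at most $n$ is
$$T_h(s)=-\log_q\|h\|_{x,q^{-s}}.$$
It is concave and piecewise linear, with integer slopes in $[0,n]$. Its slope at $s$ measures the order of vanishing of $h$ near $x$ at scale $q^{-s}$.

Let $P$ be a polynomial in one variable with values in a finite-dimensional complex normed space. Call $P$ *$R$-stable at $x$* if $\|P(z)\|\le2\|P(x)\|$ for all complex $z$ with $|z-x|\le R$.

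**Lemma 4.** *Suppose $\deg P\le d$, and let $I$ be a real interval. The proportion of $x\in I$ at which $P$ is not $R$-stable is at most $5d\,(R/|I|)^{1/2}$.*

*Proof.* Assume $P\neq0$. The function $u=\log\|P\|$ is subharmonic and at most $d\log^+|z|+O(1)$. So its Riesz measure $\mu$ has mass at most $d$. If $P(x)\neq0$, the Riesz–Hadamard representation [HK, Ch. 4] gives
$$u(z)-u(x)=\int\log\frac{|z-w|}{|x-w|}\,d\mu(w).$$
Since $\log(1+t)\le\sqrt t$, for $|z-x|\le R$ this is at most $\int(R/|x-w|)^{1/2}d\mu(w)$. The mean of that bound over $x\in I$ is at most $2\sqrt2\,d\,(R/|I|)^{1/2}$. Apply Markov's inequality at level $\log2$. ∎

### 2.2. The tangency lemma

Let $10\le J\le n$ and write $jf=(f,f',\dots,f^{(J-1)})$. Let $E$ be the space of polynomials of degree at most $q^2$ in $y=(y_0,\dots,y_{J-1})$. Give $E$ the supremum norm on the closed unit polydisc. By Bernstein's inequality, each $\partial_i=\partial/\partial y_i$ has operator norm at most $q^2$ on $E$.

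Given a nonzero $Q\in E$ and $\rho,\delta>0$, define $E$-valued polynomials in $z$ by
$$A_f(z)(y)=Q\big(jf(z)+(\delta\rho^{-i}y_i)_{i<J}\big),\qquad P_{f,\zeta}(z)=\sum_{i<J}\zeta^i\,\partial_iA_f(z).$$
Here $\zeta$ runs over the $q$-th roots of unity. If $\deg f\le n$, these $q+1$ polynomials have degree at most $q^3$. Call $f$ *good at $x$ for $(Q,\rho,\delta)$* if all of them are $q^{110}\rho$-stable at $x$.

**Lemma 5.** *Let $s,\tau$ be integers, $\rho=q^{-s}$ and $\delta=q^{100J-\tau}$. Let $f\neq g$ have degree at most $n$ and be good at $x$ for $(Q,\rho,\delta)$. Suppose that $\lfloor T_{g-f}(s)\rfloor=\tau$, and that all slopes of $T_{g-f}$ on $[s-1,s+1]$ lie in $[10J,40J]$. Then $A_f(x)$ has no zero in the closed unit polydisc.*

*Proof.* We show that $h=g-f$ approximately satisfies a linear differential equation of order less than $J$ with slowly varying coefficients. A zero of $A_f(x)$ would make this equation nontrivial, which is incompatible with the high order of vanishing of $h$.

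Replace $f(z)$ by $\delta^{-1}f(x+\rho z)$, do the same for $g$, and rescale $Q$. We may then assume $x=0$, $\rho=\delta=1$ and $\|A_f(0)\|=1$. Put $R=q^{110}$, $a_l=h^{(l)}(0)$ and $\kappa=\max_l|a_l|$. The hypotheses become
$$q^{-100J-1}<\kappa\le q^{-100J},\qquad\|h\|_{0,q}\le q^{40J}\kappa,\qquad\|h\|_{0,1/q}\le q^{-10J}\kappa.$$
In particular,
$$|a_l|\le q^{-8J}\kappa\qquad(l\le2J).\tag{2}$$

*Step 1: linearization.* Let $X(z)=\sum_{i<J}h^{(i)}(z)\partial_i$, an operator on $E$. By Taylor's formula, $A_g(z)=e^{X(z)}A_f(z)$. By (1),
$$\|X(z)\|\le q^{3+40J}\kappa\le\tfrac12\qquad(|z|\le q).$$
Hence $\|A_g(0)\|\le2$. By stability, $\|A_f\|\le2$ and $\|A_g-A_f\|\le6$ on $|z|\le R$.

Put $\Lambda(z)=X(z)A_f(z)$. On $|z|\le q$ we have
$$\|A_g-A_f-\Lambda\|\le2\|X\|^2\le2q^{6-20J}\kappa.$$
Apply Cauchy's estimates to $A_g-A_f$ on $|z|\le R$, and to $A_g-A_f-\Lambda$ on $|z|\le q$. Since $l!\le q^l$ for $l\le n$, we obtain
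$$\|\Lambda^{(l)}(0)\|\le6q^{-109J}+2q^{6-20J}\kappa\le q^{-8J}\kappa\qquad(J\le l\le n).\tag{3}$$

*Step 2: freezing the coefficients.* Write $\partial_iA_f(z)=\sum_\alpha\nu_{i\alpha}z^\alpha$, and set $a_l=0$ for $l<0$. Define
$$b_{l,\alpha}=\sum_{i<J}a_{l+i}\,\nu_{i\alpha},\qquad p_\alpha(\zeta)=\sum_{i<J}\nu_{i\alpha}\zeta^i,\qquad a(\zeta)=\sum_la_l\zeta^{-l}.$$
Then $b_{l,\alpha}=0$ unless $-J<l\le n$, and
$$\sum_lb_{l,\alpha}\zeta^{-l}=a(\zeta)p_\alpha(\zeta).$$
Let $\beta=\max_l\|b_{l,0}\|$. Then $\|a(\zeta)p_0(\zeta)\|\le q\beta$ on the unit circle.

If $\zeta^q=1$, stability of $P_{f,\zeta}$ and Cauchy's estimate give $\|p_\alpha(\zeta)\|\le2R^{-\alpha}\|p_0(\zeta)\|$. As $n+J\le q$, Fourier inversion on the $q$-th roots of unity yields
$$\|b_{l,\alpha}\|\le2qR^{-\alpha}\beta.$$
By Leibniz's rule, $\Lambda^{(l)}(0)=\sum_{\alpha\le l}\frac{l!}{(l-\alpha)!}\,b_{l-\alpha,\alpha}$. So for $0\le l\le n$,
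$$\|\Lambda^{(l)}(0)-b_{l,0}\|\le2q\beta\sum_{\alpha\ge1}(q/R)^\alpha\le\beta/2.$$
With (3), this gives $\|b_{l,0}\|\le\beta/2+q^{-8J}\kappa$ for $l\ge J$. For $l<J$, (2) and $\|\nu_{i0}\|\le q^2$ give $\|b_{l,0}\|\le q^{3-8J}\kappa$. Therefore
$$\beta\le q^{3-8J}\kappa.\tag{4}$$

*Step 3: a lower bound.* Suppose $A_f(0)$ has a zero in the polydisc. It also takes a value of modulus $1$ there, so $\max_i\|\nu_{i0}\|\ge1/(2J)$. Hence $\max_{|\zeta|=1}\|p_0(\zeta)\|\ge1/q$.

We also have $\max_{|\zeta|=1}|a(\zeta)|\ge\kappa$. By Bernstein's inequality, $|a|\ge\kappa/2$ on an arc of length $1/n$. Choose $J$ points $\zeta_t$ on this arc with mutual distances at least $1/(2nJ)$. Lagrange interpolation gives
$$1/q\le J(4nJ)^{J-1}\max_t\|p_0(\zeta_t)\|\le q^{2J-1}\max_t\|p_0(\zeta_t)\|.$$
Thus $q\beta\ge\max_t\|a(\zeta_t)p_0(\zeta_t)\|\ge q^{-2J}\kappa/2$. This contradicts (4). ∎

### 2.3. Clusters and auxiliary polynomials

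Put $B=150$ and $s_i=2Bi$. Let $i_*$ be the least index such that $s_*:=s_{i_*}$ satisfies $q^{s_*}\ge N^2q^4$. Then
$$s_*\le2\log_qN+4+2B\le q.\tag{5}$$
A *type* is a triple of integers $(i,J,\tau)$ with
$$0\le i<i_*,\qquad400\le J\le n,\qquad|\tau|\le q^2.$$
There are at most $q^5$ types. Fix one, and put
$$r=q^{-s_i},\qquad\rho=q^{-s_i-B},\qquad\delta=q^{100J-\tau},\qquad\Delta=q^{40BJ-\tau}.$$
Divide $[0,1)$ into intervals of length $r$. For each such interval $I$ we make the following construction.

**Clusters.** Give $\mathcal F$ the metric $\|f-g\|_{x_I,r}$, where $x_I$ is the left endpoint of $I$. We use the standard ball-growing procedure.

Pick an unprocessed element, and let $Z_t$ be the set of unprocessed elements within distance $te\Delta$ of it. Take the least integer $t\ge0$ with $|Z_{t+1}|\le(1+q^{-9})|Z_t|$. Since $\log N\le q$, we have $t\le2q^{10}$. Declare $Z_t$ a *cluster*, *discard* $Z_{t+1}\setminus Z_t$, and repeat with the remaining elements.

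At most $q^{-9}N$ elements are discarded. By (1), the following hold for every $x\in I$.

* **(C1)** If $f,g$ are not discarded and $\|f-g\|_{x,r}\le\Delta$, then they lie in the same cluster.
* **(C2)** If $f,g$ lie in the same cluster, then $\|f-g\|_{x,r}\le q^{11}\Delta$.

**Auxiliary polynomials.** Let $\mathcal C$ be a cluster. Call $f\in\mathcal C$ *heavy at $x\in I$* if
$$\#\{g\in\mathcal C:\|g-f\|_{x,\rho}\le q^{-\tau}\}\ge q^{-J/2}|\mathcal C|.$$

Divide $I$ into $q^B$ intervals of length $\rho$. For each left endpoint $x'$, consider those sets
$$\{g\in\mathcal C:\|g-f_*\|_{x',\rho}\le eq^{-\tau}\},\qquad f_*\in\mathcal C,$$
that have at least $q^{-J/2}|\mathcal C|$ elements. Choose a maximal disjoint collection of them. Let $\mathcal R$ be the set of all chosen centres $f_*$, over all $x'$. Then $|\mathcal R|\le q^{B+J/2}$. If $f$ is heavy at $x$, then (1) and maximality give some $f_*\in\mathcal R$ with
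$$\|f-f_*\|_{x,\rho}\le2e^2q^{-\tau}\le\delta.$$

Choose a nonzero $Q\in E$ such that $Q(jf_*(z))\equiv0$ for all $f_*\in\mathcal R$. This imposes at most $q^{B+J/2+3}<q^J$ linear conditions, and $\dim E\ge(q+1)^J$, so $Q$ exists. Evaluating $A_f(x)$ at $y_l=\delta^{-1}\rho^l(f_*-f)^{(l)}(x)$ gives:

* **(C3)** If $f$ is heavy at $x$, then $A_f(x)$ has a zero in the closed unit polydisc.

### 2.4. Choice of $x$ and $\mathcal G$

Call $f$ *bad at $x$* if, for some type and the interval $I\ni x$ of that type, either $f$ is discarded, or $f$ is not good at $x$ for the triple $(Q,\rho,\delta)$ of its cluster. By Lemma 4, the proportion of bad pairs $(f,x)\in\mathcal F\times[0,1)$ is at most
$$q^5\big(q^{-9}+(q+1)\cdot5q^3\cdot q^{-20}\big)\le2q^{-4}.$$

Exclude those $x$ at which more than $q^{-2}N$ elements are bad. Also exclude those within $q^{1-s_*}$ of a complex root of a nonzero difference $f-g$. The excluded set has measure at most $3q^{-2}\le1/q$.

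Fix any other $x\in[0,1)$. All profiles are now taken at $x$, and all clusters belong to intervals containing $x$. For a nonzero difference $h$, factorization gives $|h^{(l)}(x)|\le q^{s_*l}|h(x)|$. Hence
$$T_h(s_*)=-\log_q|h(x)|.\tag{6}$$
By (1) and the hypothesis of the theorem, we also have $T_h(0)\le1$.

Delete the elements that are bad at $x$. Then, as long as some cluster $\mathcal C$ of some type has at least one but fewer than $q^{-7}|\mathcal C|$ surviving elements, delete those elements. Each cluster is emptied at most once, so this step deletes at most $q^5q^{-7}N$ elements. Let $\mathcal G$ be the final set. Then $|\mathcal G|\ge(1-2q^{-2})N$, and
$$|\mathcal C|\le q^7|\mathcal C\cap\mathcal G|\quad\text{for every cluster }\mathcal C\text{ that meets }\mathcal G.\tag{7}$$

### 2.5. Counting close neighbours

Put $K=8000$. For a nonzero difference $h$, let $m_i$ be the right derivative of $T_h$ at $s_i$. Call $h$ *regular at $i$* if $m_i\ge K$ and $m_{i+1}\ge m_i/2$. In that case we attach to $h$ the triple $(i,J,\tau)$, where
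$$J=\lfloor m_i/20\rfloor,\qquad\tau=\lfloor T_h(s_i+B)\rfloor.$$
Then $400\le J\le n$, and all slopes of $T_h$ on $[s_i,s_{i+1}]$ lie in $[10J,40J]$.

Fix $f\in\mathcal G$. For a type $\omega=(i,J,\tau)$, let $X_\omega$ be the set of $g\in\mathcal G\setminus\{f\}$ such that $g-f$ is regular at $i$ with triple $\omega$. We claim that
$$|X_\omega|\le2q^{7-J/2}\,\#\{g\in\mathcal G\setminus\{f\}:T_{g-f}(s_i)\ge\tau-40BJ-11\}.\tag{8}$$

To see this, assume $X_\omega\neq\emptyset$, and let $\mathcal C$ be the cluster of $f$ for the type $\omega$. Every $g\in X_\omega$ has $T_{g-f}(s_i)\ge\tau-40BJ$, so $g\in\mathcal C$ by (C1). Lemma 5 and (C3) show that $f$ is not heavy at $x$. Hence
$$|X_\omega|\le q^{-J/2}|\mathcal C|\le q^{7-J/2}|\mathcal C\cap\mathcal G|,$$
by (7). Since $|\mathcal C\cap\mathcal G|\ge2$, (8) follows from (C2).

Now set $U_h(j)=T_h(s_j)-Ks_j$, and
$$V_j(u)=\#\{g\in\mathcal G\setminus\{f\}:U_{g-f}(j)\ge u\}.$$
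Put $u_0=1+4Bn$ and $\theta=1/(1200B)$. We prove by strong induction on $j\le i_*$ that
$$V_j(u)\le Nq^{-\theta(u-u_0)}\qquad\text{for all real }u.\tag{9}$$

First note that $U_h(l+1)-U_h(l)\le2B(m_l-K)$. At a nonregular index $l$, either this increment is negative or $m_{l+1}<m_l/2$. The $m_l$ are nonincreasing, so summing a geometric series gives
$$U_h(j)\le U_h(i)+4Bm_i\quad\text{if $h$ has no regular index in }[i,j).\tag{10}$$

For $u\le u_0$, (9) is trivial. Let $u>u_0$, and let $h=g-f$ be counted by $V_j(u)$. By (10) and $T_h(0)\le1$, $h$ has a regular index below $j$. In particular, $V_0(u)=0$.

Let $i<j$ be the last regular index of $h$, with triple $\omega=(i,J,\tau)$. Applying (10) from $i+1$ gives
$$u\le U_h(j)\le U_h(i)+6Bm_i\le U_h(i)+240BJ.$$
Since $T_h(s_i)<\tau+1$, it follows that
$$\tau\ge u+Ks_i-240BJ-1.\tag{11}$$
In particular $\tau\ge-q^2$. Also $\tau\le1+ns_*\le q^2$. So $\omega$ is a type.

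For every type with $i<j$ that satisfies (11), the bound (8) and the induction hypothesis give
$$|X_\omega|\le2q^{7-J/2}\,V_i(u-300BJ)\le2q^{7-J/4}\,Nq^{-\theta(u-u_0)}.$$
We have $J\ge400$, and there are at most $q^5$ types. Summing over them proves (9).

By (9), $V_{i_*}(u)=0$ whenever $u>u_0+\theta^{-1}\log_qN$. By (5) and (6), all distinct $f,g\in\mathcal G$ therefore satisfy
$$-\log_q|f(x)-g(x)|\le Ks_*+u_0+\theta^{-1}\log_qN\le C(n+\log_qN).$$
This proves Theorem 3. ∎

## 3. Several variables and the proof of Theorem 2

We use a standard fact about polynomials of degree at most $n$ in a fixed number of variables. The norm of the coefficient vector and the supremum norm on the unit cube agree up to a factor $e^{O(n)}$.

**Corollary 6.** *Let $\mathcal F$ consist of $N$ polynomial maps $\mathbb C^d\to\mathbb C^m$ of degree at most $n$ that are $\eta$-separated in the supremum norm on $[0,1]^d$. Let $q\ge\max(2,n,\log N)$. For $x\in[0,1]^d$ outside a set of measure at most $d/q$, some $(1-d/q)N$ or more of the values $f(x)$ are $\eta(Nq^n)^{-C}$-separated. Here $C=C(d,m)$.*

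*Proof.* First let $d=1$. For each pair, choose a value $v$ of $f-g$ on $[0,1]$ with Euclidean norm at least $\eta$. A random unit linear form $\lambda$ satisfies $|\lambda(v)|<t\|v\|$ with probability at most $mt^2$. So some $\lambda$ has $|\lambda(v)|\ge\eta/(N\sqrt m)$ for all pairs. Theorem 3, applied to the rescaled polynomials $\lambda\circ f$, gives separation $\eta\,m^{-1/2}(Nq^n)^{-C}$ with $C$ absolute.

For general $d$, regard $f$ as a polynomial in $x_1$ whose values are coefficient vectors in $\mathbb C^{m(n+1)^{d-1}}$. Apply the case $d=1$. For each nonexceptional $x_1$, apply induction on $d$ to the resulting subfamily. The set of $x$ for which the conclusion holds is closed, so Fubini's theorem applies. ∎

Now let $\mathbf G$ be as in Theorem 2. It is unirational over $\mathbb Q$ [Bo, Theorem 18.2]. So there is a rational map $\phi:\mathbb A^d\dashrightarrow\mathbf G^k$ over $\mathbb Q$ that is defined and submersive near $[0,1]^d$.

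The group $\mathbf G(\mathbb Q)$ is dense in $G$ [PR, Theorem 7.7]. Hence the images of the open cube under the countably many rational translates of $\phi$ cover $G^k$. To prove that a Borel property holds almost everywhere, it therefore suffices to prove it for $\mathbf g=\phi(x)$, for almost every $x\in[0,1]^d$ and each such translate.

Let $\Theta\in\mathbb Z[x]$ be a common denominator for the entries of the $g_i^{\pm1}$. Every word $w$ of length at most $n$ has the form
$$w(\phi(x))=P_w(x)/\Theta(x)^n,$$
where $P_w$ is a matrix of integer polynomials of degree $O(n)$. The degree bound is the same for all translates.

The set $\mathcal F_n$ of these $P_w$ has at most $(2k+1)^n$ elements. By integrality, it is $e^{-O(n)}$-separated on the cube. For almost every $x$, the map $P\mapsto P(x)/\Theta(x)^n$ is a bijection from $\mathcal F_n$ to $W_n(\phi(x))$.

*Proof of Theorem 2.* Apply Corollary 6 to $\mathcal F_n$ with $q=n^{A+2}$. The exceptional measures are summable, and $|\Theta|^n\le e^{O(n)}$ on the cube. The Borel–Cantelli lemma completes the proof. ∎

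We also need a weak form of the Kaloshin–Rodnianski bound.

**Lemma 7.** *For almost every $\mathbf g\in G^k$ and all large $n$, the set $W_n(\mathbf g)$ is $e^{-n^3}$-separated.*

*Proof.* Let $P\neq0$ be a real polynomial of degree at most $n'$. By the Remez inequality of [BrG], the subset of $[0,1]^d$ where $|P|\le t\sup_{[0,1]^d}|P|$ has measure at most $4d\,t^{1/n'}$. So each pair in $\mathcal F_n$ violates the conclusion on a set of measure $O(e^{-cn^2})$. Sum over pairs and over $n$, and apply the Borel–Cantelli lemma. ∎

## 4. Exponentially many exponentially separated words

We use three standard facts about a compact connected semisimple group.

* The pairs that generate a dense subgroup form an open set of full measure [Fi].
* Almost every tuple freely generates a free group [Ep].
* The closure of a nonempty subsemigroup is a subgroup.

**Proposition 8.** *Let $G$ be a compact connected simple Lie group with trivial centre. There are $c,C>0$, depending only on $G$, with the following property. For $k\ge2$, almost every $\mathbf g\in G^k$ and all large $n$, the set $S_n(\mathbf g)$ contains at least $k^{cn}$ elements that are $k^{-Cn}$-separated.*

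The logarithm in Theorem 2 comes from the factor $q^n$ in Theorem 3. To avoid it, we deform $\mathbf g$ along a twist in the sense of Goldman [Go]. We choose exponentially many words of length at most $n$ whose degree in the twist parameter is only $O(n/\log n)$.

*Proof.* Let $D=\dim G$. View $G$ as a unitary group on the irreducible module $V=\mathfrak g_{\mathbb C}$, and measure distances in the operator norm. Since $\mathfrak g$ has a basis with rational structure constants, Lemma 7 applies to $G$.

Fix a maximal torus $T$ and a regular dominant cocharacter $\chi:S^1\to T$. On $V$ we have
$$\chi(z)=\sum_{j=-r}^rz^j\,\Pi_j,$$
where $r\ge1$ and $\Pi_r$ is the orthogonal projection onto the highest root line $\mathbb C\xi$, with $\|\xi\|=1$. We give $\mathbb P(V)$ the metric $\|v\wedge v'\|$, for unit vectors $v,v'$.

*Step 1: generic conditions.* Write $\mathbf g=(a,b,g_3,\dots,g_k)$. Call the $k$ elements
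$$ab,\quad ba,\quad g_3,\ \dots,\ g_k$$
the *letters*, and let $\Gamma$ be the semigroup they generate. Almost every $\mathbf g$ satisfies:

1. $\Gamma$ is dense in $G$;
2. for all large $\ell$, the $k^\ell$ products of $\ell$ letters are pairwise $e^{-9\ell^3}$-separated.

Condition 2 follows from freeness and Lemma 7. For condition 1, note that $p=ab$ and $a$ are independent and Haar distributed, and that $ba=a^{-1}pa$. Almost surely $p$ generates a dense subgroup of a maximal torus. So $\overline\Gamma$ contains two independent random maximal tori. These have the same law as the maximal tori through two independent Haar elements, so they almost surely generate a dense subgroup.

Until Step 5, fix a tuple satisfying both conditions and with $ab\in T$.

*Step 2: blocks.* We claim that for all large $\ell$ there is a set $\mathcal U$ of products of at most $2\ell$ letters with $k^{\ell/(2D)}\le|\mathcal U|\le k^\ell$, such that for all distinct $u,u'\in\mathcal U$,
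$$\|u\xi\wedge u'\xi\|\ge e^{-\ell^4},\qquad|\langle au\xi,\xi\rangle|\ge\tfrac12.\tag{12}$$
Implied constants in this step may depend on $\mathbf g$.

Let $\mathfrak h$ be the Lie algebra of the stabilizer of $[\xi]$. By density, $\bigcap_{v\in\Gamma}\operatorname{Ad}(v)\mathfrak h$ is a proper ideal, so it is zero. Some $D$ elements $v_1,\dots,v_D\in\Gamma$ already give zero intersection. The map
$$G\to\mathbb P(V)^D,\qquad g\mapsto([gv_j\xi])_{j\le D}$$
is then an immersion of a compact manifold. So the preimage of a product of $\eta$-balls is covered by $O(1)$ balls of radius $O(\eta)$.

Take $\eta=e^{-\ell^4}$. By condition 2, each such preimage contains $O(1)$ of the $k^\ell$ products $w$ of $\ell$ letters. Hence, for some $j$, the lines $[wv_j\xi]$ contain an $\eta$-separated subset of size $\gg k^{\ell/D}$.

By density, there is a finite set $Y\subset\Gamma$ such that every $g\in G$ satisfies $\|ayg-1\|\le1/2$ for some $y\in Y$. A single $y$ works for a proportion at least $1/|Y|$ of the selected elements $wv_j$. The corresponding elements $ywv_j$ form the required set $\mathcal U$.

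*Step 3: the twist.* For $x\in[0,1]$ put
$$t(x)=\chi\Big(\frac{1+\mathrm ix}{1-\mathrm ix}\Big),\qquad\mathbf g_x=\big(t(x)a,\ b\,t(x)^{-1},\ g_3,\dots,g_k\big).$$
Since $t(x)$ commutes with $ab$, the tuple $\mathbf g_x$ has the same letters as $\mathbf g$.

For large $n$, let $\ell=\lceil\log n\rceil$ and $M=\lfloor n/(5\ell)\rfloor$. For $\mathbf u\in\mathcal U^M$ define
$$w_{\mathbf u}(x)=u_1\,t(x)a\;u_2\,t(x)a\cdots u_M\,t(x)a.$$
This is a product of at most $M(4\ell+1)\le n$ members of $\mathbf g_x$. Observe that
$$(1+x^2)^r\,t(x)=\sum_j(1+\mathrm ix)^{r+j}(1-\mathrm ix)^{r-j}\,\Pi_j$$
is a polynomial whose value at $x=-\mathrm i$ is $4^r\Pi_r$. Thus $F_{\mathbf u}(x)=(1+x^2)^{rM}w_{\mathbf u}(x)$ is a polynomial of degree at most $2rM$.

*Step 4: separation.* Suppose $\mathbf u$ and $\mathbf u'$ first differ at the index $j$. Let $F,\widetilde F$ be the polynomials formed in the same way from their blocks with indices $j,\dots,M$. For real $x$, the common prefix is a unitary matrix times a scalar that is at least $1$. So $\|F_{\mathbf u}-F_{\mathbf u'}\|\ge\|F-\widetilde F\|$ on $[0,1]$.

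At $x=-\mathrm i$ we have
$$F(-\mathrm i)\,a^{-1}\xi=4^{r(M-j+1)}\Big(\prod_{l>j}\langle au_l\xi,\xi\rangle\Big)\,u_j\xi.$$
By (12), the scalar has modulus at least $1$. Likewise $\widetilde F(-\mathrm i)a^{-1}\xi\in\mathbb Cu'_j\xi$. So (12) gives $\|F(-\mathrm i)-\widetilde F(-\mathrm i)\|\ge e^{-\ell^4}$. Since the degree is $O(M)$,
$$\max_{[0,1]}\|F_{\mathbf u}-F_{\mathbf u'}\|\ge e^{-\ell^4-O(M)}\ge e^{-n}.$$

Apply Corollary 6 with $d=1$ and $q=n^2$. For large $n$, the number $N=|\mathcal U|^M$ satisfies $k^{n/(12D)}\le N\le k^n$, and $q^{2rM}\le e^{rn}$. So for $x$ outside a set of measure $n^{-2}$, at least half of the elements $w_{\mathbf u}(x)$ are $k^{-Cn}$-separated, where $C$ depends only on $G$. By the Borel–Cantelli lemma, $\mathbf g_x$ satisfies the conclusion of the proposition for almost every $x$, with $c=1/(13D)$.

*Step 5: Fubini.* Use the coordinates $(p,a,g_3,\dots,g_k)$ with $p=ab$, which preserve Haar measure. By Weyl's integration formula, a conjugation-invariant Borel set is null exactly when its intersection with $T\times G^{k-1}$ is null there. In particular, conditions 1 and 2 hold almost everywhere on $T\times G^{k-1}$.

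Let $\mathcal B$ be the set of tuples for which the conclusion fails. It is Borel and conjugation-invariant. For almost every point of $T\times G^{k-1}$, we have shown that $(p,t(x)a,g_3,\dots,g_k)\notin\mathcal B$ for almost every $x$. Fubini's theorem and invariance of Haar measure show that $\mathcal B\cap(T\times G^{k-1})$ is null. Hence $\mathcal B$ is null. ∎

## 5. Proof of Theorem 1

Let $G$ be compact, connected and semisimple, and put $D=\dim G$. Write $\mathcal N(A,\rho)$ for the least number of $\rho$-balls covering $A$. We use the following theorem, which builds on work of Bourgain–Gamburd and de Saxcé. It holds for every connected perfect Lie group.

**Product theorem** (He and de Saxcé [HS, Theorem 1.2 of the arXiv version]). *There is a neighbourhood $\Omega$ of $1$ in $G$ such that for every $\kappa>0$ there is $\sigma>0$ with the following property, for all small $\delta$. Suppose $A\subset\Omega$ satisfies:*

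* *(i) $\mathcal N(A,\delta)\le\delta^{-D+\kappa}$;*
* *(ii) $\mathcal N(\pi_{G/H}(A),\rho)\ge\delta^\sigma\rho^{-\kappa}$ for all $\rho\ge\delta$ and all proper closed connected normal subgroups $H$;*
* *(iii) for every proper closed connected subgroup, some element of $A$ is at distance more than $\delta^\sigma$ from it.*

*Then $\mathcal N(AAA,\delta)\ge\delta^{-\sigma}\mathcal N(A,\delta)$.*

Almost every $\mathbf g$ generates a dense semigroup and satisfies Proposition 8 in each simple adjoint quotient of $G$. Fix such a tuple and write $S_n=S_n(\mathbf g)$. Implied constants and the required smallness of $\delta$ may depend on $\mathbf g$. The constants $\kappa,\sigma,C_1,C_2$ depend only on $G$.

*Step 1: almost full dimension.* Let $c$ and $C\ge1$ be constants from Proposition 8 that work for all the simple quotients. Put
$$\kappa=\min(c/C,\,1/10),\qquad n_\delta=\lceil\log_k(1/\delta)\rceil.$$
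Each quotient $G/H$ in (ii) maps onto a simple adjoint quotient of $G$. Using Proposition 8 at length $C^{-1}\log_k(1/\rho)-O(1)$, we get
$$\mathcal N(\pi_{G/H}(S_{n_\delta}),\rho)\gg\rho^{-\kappa}\qquad(\rho\ge\delta).\tag{13}$$

By density, choose $n_0$ such that $S_{n_0}^{-1}\Omega=G$ and such that $S_{n_0}\cap\Omega$ contains a pair generating a dense subgroup. Let $m\ge n_\delta\ge n_0$, and put $A=S_{2m}\cap\Omega$.

We have $S_m\subset S_{n_0}^{-1}A$. So (13) gives (ii) for small $\delta$, and also $\mathcal N(A,\delta)\gg\mathcal N(S_m,\delta)$. Condition (iii) holds for small $\delta$ because the generating pairs form an open set. Therefore either
$$\mathcal N(S_{2m},\delta)>\delta^{-D+\kappa}\qquad\text{or}\qquad\mathcal N(S_{6m},\delta)\ge\delta^{-\sigma/2}\mathcal N(S_m,\delta).$$

Take $m=n_\delta,\,6n_\delta,\,6^2n_\delta,\dots$ in turn. Since $\mathcal N(G,\delta)\ll\delta^{-D}$, the second alternative can occur at most $2D/\sigma+1$ times in a row. Hence
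$$\mathcal N(S_m,\delta)>\delta^{-D+\kappa}\quad\text{for some }m\le C_1\log_k(1/\delta).$$

*Step 2: filling a ball.* We use the usual multiplicity argument. Let $\varphi$ be the uniform probability density on the $\delta$-neighbourhood of this $S_m$. Then $\|\varphi\|_2^2\ll\delta^{-\kappa}$.

Let $\pi$ be an irreducible unitary representation, of dimension $d_\pi$. Plancherel's formula gives $\|\hat\varphi(\pi)\|_{\rm op}^2\le\|\varphi\|_2^2/d_\pi$. Since $G$ is semisimple, Weyl's dimension formula shows that the highest weight of $\pi$ has norm $O(d_\pi)$. So $\pi$ is $O(d_\pi)$-Lipschitz. Fourier inversion now gives
$$\operatorname{Lip}(\varphi^{*4})\ll\sum_\pi d_\pi^2\,\|\hat\varphi(\pi)\|_{\rm HS}^2\,\|\hat\varphi(\pi)\|_{\rm op}^2\le\|\varphi\|_2^4\ll\delta^{-2\kappa}.$$

The maximum of $\varphi^{*4}$ is at least $1$, and $2\kappa\le1/5$. So $\varphi^{*4}$ is positive on a ball of radius $\delta^{1/4}$. Every point of that ball is within $4\delta$ of $S_{4m}$.

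Put $\varepsilon=4\delta$. We have shown that for every small $\varepsilon$ there is $z\in G$ with the following property. Each point within $\sqrt\varepsilon$ of $z$ is within $\varepsilon$ of a product of at most $C_2\log_k(1/\varepsilon)$ generators.

*Step 3: summing over scales.* Given $g\in G$, choose $w\in S_{L_{\mathbf g}(\sqrt\varepsilon)}$ within $\sqrt\varepsilon$ of $gz^{-1}$. Then $w^{-1}g$ is within $\sqrt\varepsilon$ of $z$, so Step 2 applies to it. Hence for all $\varepsilon<\varepsilon_0(\mathbf g)$,
$$L_{\mathbf g}(\varepsilon)\le L_{\mathbf g}(\sqrt\varepsilon)+C_2\log_k(1/\varepsilon).$$
Iterating gives
$$L_{\mathbf g}(\varepsilon)\le2C_2\log_k(1/\varepsilon)+L_{\mathbf g}(\varepsilon_0).$$
The last term is finite by density. Theorem 1 follows with $C_G=3C_2$. ∎

## References

[ABRS] M. Aka, E. Breuillard, L. Rosenzweig, N. de Saxcé, *Diophantine approximation on matrices and Lie groups*, arXiv:1603.03800.

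[BG1] J. Bourgain, A. Gamburd, *On the spectral gap for finitely-generated subgroups of SU(2)*, Invent. Math. 171 (2008).

[BG2] J. Bourgain, A. Gamburd, *A spectral gap theorem in SU(d)*, J. Eur. Math. Soc. 14 (2012).

[Bo] A. Borel, *Linear Algebraic Groups*, 2nd ed., Springer, 1991.

[BrG] Yu. Brudnyi, M. Ganzburg, *On an extremal problem for polynomials in n variables*, Math. USSR Izv. 7 (1973).

[BS] Y. Benoist, N. de Saxcé, *A spectral gap theorem in simple Lie groups*, Invent. Math. 205 (2016).

[BSZ] A. Bouland, V. Shyaka, C. Zhang, *Breaking the cubic barrier for the inverse-free Solovay–Kitaev algorithm*, arXiv:2610.03655.

[Ep] D. B. A. Epstein, *Almost all subgroups of a Lie group are free*, J. Algebra 19 (1971).

[ESZ] J. Ellenberg, J. Solymosi, J. Zahl, *New bounds on curve tangencies and orthogonalities*, Discrete Analysis 2016:18.

[Fi] M. Field, *Generating sets for compact semisimple Lie groups*, Proc. Amer. Math. Soc. 127 (1999).

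[GGW] S. Gan, S. Guo, H. Wang, *A restricted projection problem for fractal sets in $\mathbb R^n$*, Camb. J. Math. 12 (2024).

[GJS] A. Gamburd, D. Jakobson, P. Sarnak, *Spectra of elements in the group ring of SU(2)*, J. Eur. Math. Soc. 1 (1999).

[Go] W. Goldman, *Invariant functions on Lie groups and Hamiltonian flows of surface group representations*, Invent. Math. 85 (1986).

[GUV] V. Guruswami, C. Umans, S. Vadhan, *Unbalanced expanders and randomness extractors from Parvaresh–Vardy codes*, J. ACM 56 (2009).

[HK] W. Hayman, P. Kennedy, *Subharmonic Functions*, Vol. 1, Academic Press, 1976.

[HRC] A. Harrow, B. Recht, I. Chuang, *Efficient discrete approximations of quantum gates*, J. Math. Phys. 43 (2002).

[HS] W. He, N. de Saxcé, *Sum-product for real Lie groups*, J. Eur. Math. Soc. 23 (2021); arXiv:1806.06375.

[Ki] A. Kitaev, *Quantum computations: algorithms and error correction*, Russian Math. Surveys 52 (1997).

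[KR] V. Kaloshin, I. Rodnianski, *Diophantine properties of elements of SO(3)*, Geom. Funct. Anal. 11 (2001).

[KT] I. Kalev, A. Ta-Shma, *Unbalanced expanders from multiplicity codes*, APPROX/RANDOM 2022.

[Ku] G. Kuperberg, *Breaking the cubic barrier in the Solovay–Kitaev algorithm*, arXiv:2306.13158.

[LPS] A. Lubotzky, R. Phillips, P. Sarnak, *Hecke operators and distributing points on the sphere I*, Comm. Pure Appl. Math. 39 (1986).

[PR] V. Platonov, A. Rapinchuk, *Algebraic Groups and Number Theory*, Academic Press, 1994.

[PS] O. Pikhurko, K. Sakamoto, *A zero-one law for the spectral gap property of pairs in SU(2)*, arXiv:2603.17869.

[V1] P. Varjú, *Random walks in compact groups*, Doc. Math. 18 (2013).

[V2] P. Varjú, *Diophantine property in the group of affine transformations of the line*, arXiv:1211.3647.

[Za] J. Zahl, *On maximal functions associated to families of curves in the plane*, arXiv preprint, 2023.
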